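\documentclass[a4paper]{report}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{defi}{Definition}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{rem}{Remark}
\def\bC{\mathbb C}\def\bR{\mathbb R}\def\bZ{\mathbb Z}
\def\cE{\mathcal E}\def\cV{\mathcal V}\def\cF{\mathcal F}
\def\tr{\operatorname{tr}}

\title{Dyson's Instability and the Divergence of Renormalized\\ Gauge Theories in Four Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dyson argued in 1952 that the renormalized perturbation series of quantum electrodynamics diverge. We prove this for spinor QED on a Euclidean four-torus with photon mass $M$, for all $M$ outside a set of logarithmic capacity zero. The $k$-th coefficient of the free energy, and of the electron propagator at any fixed momentum, exceeds $(k!)^{1/2-\epsilon}$ for infinitely many $k$. For massless $SU(N)$ Yang-Mills theory on the torus, we prove the same statement with $(k!)^{1-\epsilon}$ for the effective potential at almost every thermal holonomy. The ultraviolet cut-off is removed. The finite renormalizations are arbitrary formal series in the coupling, with coefficients polynomial in $M$, respectively in the background connection.
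\end{abstract}

\chapter*{Introduction}

Perturbative quantum field theory constructs its observables as formal power series in $\hbar$. This is true of causal perturbation theory, and of the deformation quantization around classical solutions which Collini~\cite{Col} obtained for a scalar field by Fedosov's method. Whether such series converge is one of the problems left open in~\cite{Col}. The treatment of fermions and gauge fields is another. Here we take up the question of convergence for gauge theories, where it was first asked.

The expected answer goes back to Dyson~\cite{Dys}. If the series of quantum electrodynamics converged, they would define the theory also at small negative coupling. There, like charges attract and the vacuum is unstable. Semiclassical estimates of this instability predict that the $k$-th coefficient grows like $\Gamma(k/2)$~\cite{IPZ,BF}, and particular graphs, the renormalons, grow like $k!$~\cite{tH}. Divergence was proved for bosons in two dimensions by Jaffe~\cite{Jaf}, and for $\phi^4_3$ by de Calan and Rivasseau~\cite{CR82}. In four dimensions there are \emph{upper} bounds $c^kk!$, both for $\phi^4$~\cite{CR81,Kop} and for QED~\cite{FHRW}. The difficulty of lower bounds is discussed in~\cite{Kop,HRS}. We know of no proof of divergence for a renormalized gauge theory in four dimensions.

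In this work we give such proofs on a Euclidean four-torus, i.e.\ at positive temperature in a periodic box. A set in $\bC$ is \emph{polar} if it has logarithmic capacity zero. Such a set has Hausdorff dimension zero, so it meets $\bR$ in a null set. Our results are the following, with $\epsilon>0$ arbitrary.
\begin{itemize}
\item In QED with photon mass $M$ outside a polar set, the $k$-th coefficient of the free energy exceeds $(k!)^{1/2-\epsilon}$ infinitely often. The same holds for the photon propagator at zero momentum and the electron propagator at every momentum (thm.~\ref{QED}).
\item In massless $SU(N)$ Yang-Mills theory, the $k$-th coefficient of the effective potential exceeds $(k!)^{1-\epsilon}$ infinitely often, at almost every holonomy around the thermal circle (thm.~\ref{YM}).
\end{itemize}

Three obstacles stand in the way of a proof.
\begin{enumerate}
\item Fermion loops, gauge vertices and counterterms give contributions of both signs. No subfamily of graphs bounds the sum from below.
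\item The growth $\Gamma(k/2)$ is far below the available upper bounds. It cannot be isolated as a leading term with a smaller remainder.
\item The finite renormalizations are themselves formal series. They may diverge, and might cancel the divergence we are looking for.
\end{enumerate}
We deal with them as follows.
\begin{enumerate}
\item We let the photon mass, or the holonomy, be a complex variable $z$. On the torus every coefficient is meromorphic in the whole $z$-plane. Its leading pole at $z=0$ is given exactly by a finite-dimensional integral over constant fields, where positivity is available. The role of constant fields in finite volume is familiar, see~\cite{End} for QED and~\cite{Cos} for Yang-Mills theory.
\item We prove a crude bound $c_R^{k+1}(k!)^{32}$ for $|z|\le R$, away from the poles, whose exponent does not depend on $R$. A Liouville-type argument then carries the growth of the leading poles to all $z$ outside a polar set. This is modelled on the dichotomy of Ilyashenko and P\'erez-Marco for series with polynomial coefficients, see~\cite{PM}.
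\item If an observable has moderate growth for a non-polar set of $z$, then the finite renormalizations can be replaced by series of moderate growth without changing that observable. This is a case of Artin approximation~\cite{Art} for Gevrey series~\cite{Zur}, which we prove directly.
\end{enumerate}

The finite volume is essential to the method, and we do not show that the exceptional sets are empty. In particular, Dyson's conjecture for massless photons in infinite volume is not settled here.

\medskip\noindent{\bf Chapter~\ref{ch1}} treats the finite-dimensional integrals.

\noindent{\bf Chapter~\ref{ch2}} defines renormalized theories on the torus and proves the bounds which are uniform in the order.

\noindent{\bf Chapter~\ref{ch3}} shows that the growth of the leading poles is a lower bound for the growth at generic $z$.

\noindent{\bf Chapter~\ref{ch4}} applies this to QED and Yang-Mills theory. The approximation lemma is proved in the appendix.

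\chapter{Divergence in finite dimensions}\label{ch1}

\section{The order of a formal series}

The letter $c$ denotes positive constants which may change from line to line, and $0^0=1$.

\begin{defi}
The \emph{order} of $f=\sum_k f_k\hbar^k\in\bC[[\hbar]]$ is
\[
\sigma(f):=\limsup_{k\to\infty}\frac{\log^+|f_k|}{k\log k}\in[0,\infty].
\]
A series $F=\sum_kF_k(x)$ in several variables, with $F_k$ homogeneous of degree $k$, has \emph{finite order} if $|F_k(x)|\le c^{k+1}k^{\theta k}|x|^k$ for some $c,\theta$ and all $k$.
\end{defi}

A convergent series has order $0$. If $\sigma(f)\ge s>0$, then for each $\epsilon>0$ we have $|f_k|\ge (k!)^{s-\epsilon}$ for infinitely many $k$.

\begin{lemma}\label{trunc}
Let $F_0=0$ and $|F_k(x)|\le(\lambda k^\theta|x|)^k$ with $\theta\ge0$. If $\Phi$ is holomorphic near the disc $|y|\le\frac12$, then the homogeneous parts of $\Phi(F)$ are bounded by $c_\Phi(3\lambda k^\theta|x|)^k$. In particular, $\sigma(\log f)=\sigma(f)$ if $f_0=1$.
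\end{lemma}
\begin{proof}
The part of degree $K$ of $\Phi(F)$ is also that of $\Phi(F_1+\dots+F_K)$. On the ball $|x|\le(3\lambda K^\theta)^{-1}$ we have $|F_1+\dots+F_K|\le\frac12$, so Cauchy's estimate applies. For the last claim take $\Phi(y)=\log(1+y)$ and $\Phi(y)=e^y$.
\end{proof}

\section{Electrons in a constant potential}

Fix a torus $T=\prod_{\mu=0}^3\bR/\ell_\mu\bZ$ of volume $|T|$, and put $\beta=\ell_0$. Periodic fields have momenta in $\Gamma=\prod_\mu(2\pi/\ell_\mu)\bZ$. Spinors are antiperiodic in $x^0$ and have momenta in $\Gamma_F=\Gamma+(\pi/\beta,0,0,0)$. Fix $m>0$ and let $h_p(a)=(p+a)^2+m^2$, where the square is bilinear for complex $a$.

The gauge invariant Dirac determinant in a constant potential $a\in\bR^4$ is given by
\begin{equation}\label{det}
\log D(a):=-2\int_0^\infty\frac{dt}{t}\sum_{p\in\Gamma_F}\left(e^{-th_p(a)}-e^{-th_p(0)}\right).
\end{equation}
By Poisson summation, the sum and its $a$-derivatives are exponentially small as $t\to0$. Thus $D$ is smooth, positive, even and $\Gamma$-periodic.

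\begin{lemma}\label{lemD}
$D$ extends to an entire function on $\bC^4$ with the following properties.
\begin{enumerate}
\item[(i)] $D/\prod_{p\in S}h_p^2$ is entire for every finite set $S\subset\Gamma_F$.
\item[(ii)] $D(i\mu)\ge0$ for $\mu\in\bR^4$.
\item[(iii)] The mean of $D(i\mu)$ over the sphere $|\mu|=\rho$ is at least $e^{c\rho^4}$ for large $\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t_p$ be the Taylor polynomial of degree four of $\log(h_p/h_p(0))$ at $a=0$, and let $\pi_p=e^{-t_p}h_p/h_p(0)$. For fixed $a\in\bC^4$ we can factor
\[
h_p(sa)/h_p(0)=(1-su_1)(1-su_2),\qquad |u_i|\le3|a|\,h_p(0)^{-1/2}.
\]
Then $\pi_p(a)=e_4(u_1)e_4(u_2)$, with the Weierstrass factor $e_4(u)=(1-u)e^{u+\dots+u^4/4}$. This factor satisfies $\log|e_4(u)|\le c|u|^5$, and $|e_4(u)-1|\le|u|^5$ for $|u|\le1$. Since $\sum_ph_p(0)^{-5/2}<\infty$, the product $\prod_p\pi_p$ is entire and bounded by $e^{c|a|^5}$.

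After five differentiations, sum and integral in~\eqref{det} converge absolutely and can be interchanged. Hence $\frac12\log D$ and $\sum_p\log\pi_p$ have the same fifth derivatives on $\bR^4$. Therefore
\[
D=\Psi^2,\qquad\Psi=e^Q\prod_p\pi_p,\qquad |D(a)|\le e^{c(1+|a|)^5},
\]
with a real polynomial $Q$ of degree at most four. This gives (i). The entire function $\Psi$ is real and even on $\bR^4$, hence real on $i\bR^4$. This gives (ii).

For (iii), let $\omega_{\bf p}=({\bf p}^2+m^2)^{1/2}$, where $\bf p$ runs over the spatial momenta. Then
\[
\Psi(a_0,0,0,0)=\prod_{\bf p}\frac{\cosh\beta\omega_{\bf p}+\cos\beta a_0}{\cosh\beta\omega_{\bf p}+1}.
\]
Indeed, for real $a_0$ the logarithms of both sides are periodic and vanish at $0$. They have the same fifth derivative, by the Hadamard factorization of $\cosh\beta\omega+\cos\beta a_0$, whose zeros are $-p_0\pm i\omega$. At $a_0=i\rho$ all factors are at least $1$. For large $\rho$, at least $c\rho^3$ of them have $\omega_{\bf p}\le\rho/2$ and exceed $e^{\beta\rho/2}/4$. So $D(i\rho,0,0,0)\ge e^{c\rho^4}$.

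It remains to pass from one point to the mean. By Cauchy's estimate at radius $2\rho$, a Taylor polynomial $t(\mu)$ of $D(i\mu)$ of degree $n\le c\rho^5$ approximates it within $1$ on the sphere $|\mu|=\rho$. There $t\ge-1$ and $\max t\ge e^{c\rho^4}-1$. On each great circle $t$ is a trigonometric polynomial of degree at most $n$. By Bernstein's inequality, $t\ge\frac12\max t$ on a cap of angular radius $1/(2n)$. This cap has relative area at least $cn^{-3}$, and $D(i\mu)\ge0$ elsewhere.
\end{proof}

For a formal power series $f$ in $a\in\bC^4$, the formal Gaussian average with variance $\tau$ is
\[
\cE_\tau[f]:=\sum_{k\ge0}\frac{\tau^k}{2^kk!}(\Delta^kf)(0).
\]

\begin{prop}\label{dyson}
The series $\log\cE_\tau[D]$ has order at least $\frac12$. The same holds for $\cE_\tau[Dx]/\cE_\tau[D]$ whenever $x$ is a rational function such that $Dx$ is entire, $x(0)\ne0$, and $x(i\mu)\to0$ as $|\mu|\to\infty$ in $\bR^4$.
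\end{prop}
\begin{proof}
For entire $f$, let $b_f(u)$ be $u$ times the mean of $f(i\mu)$ over $|\mu|^2=2u$. In four dimensions, the mean of $f$ over the real sphere of radius $\rho$ is $\sum_k\rho^{2k}\Delta^kf(0)/(4^kk!(k+1)!)$. Continuing this to imaginary $\rho$, we get
\begin{equation}\label{borel}
\cE_\tau[f]=\sum_k f_k\tau^k\quad\Longrightarrow\quad b_f(u)=\sum_k(-1)^kf_k\frac{u^{k+1}}{(k+1)!}.
\end{equation}
By lemma~\ref{lemD}, $b:=b_D$ is non-negative for $u\ge0$, and $b(u)\ge e^{cu^2}$ for large $u$. If $\sigma(\cE_\tau[D])<\frac12$, then by~\eqref{borel} $b$ would be an entire function of order less than $2$. So $\sigma(\cE_\tau[D])\ge\frac12$, and lemma~\ref{trunc} gives the first claim.

Suppose that $H=\cE_\tau[Dx]/\cE_\tau[D]=\sum_lH_l\tau^l$ has order less than $\frac12$. Put
\[
\eta(v)=\sum_{l\ge1}(-1)^lH_l\frac{v^{l-1}}{(l-1)!}.
\]
Then $|\eta(v)|\le c\exp(v^\gamma)$ for $v\ge0$, with some $\gamma\in(1,2)$. By~\eqref{borel},
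\[
b_{Dx}(u)=x(0)\,b(u)+\int_0^u\eta(v)\,b(u-v)\,dv.
\]
Choose $\gamma'\in(\gamma,2)$. The function $b(u)\exp(-u^{\gamma'})$ tends to infinity, so there are arbitrarily large $u$ at which it equals its maximum over $[0,u]$. For these $u$ and $0\le v\le u$,
\[
b(u-v)\le b(u)\exp(-vu^{\gamma'-1}),\qquad|\eta(v)|\le c\exp(vu^{\gamma-1}).
\]
The integral is therefore $o(b(u))$, and $b_{Dx}(u)/b(u)\to x(0)\neq0$ along these $u$. But $D(i\mu)\ge0$ and $x(i\mu)\to0$ imply $b_{Dx}(u)/b(u)\to0$, a contradiction.
\end{proof}

\begin{rem}
This is Dyson's mechanism. The Fourier coefficients of $D$ in $a_0$ are partition functions at fixed charge $n$, which the Pauli principle suppresses like $\exp(-c|n|^{4/3})$. The Gaussian average multiplies them by $\exp(-\tau\beta^2n^2/2)$, and this factor wins for every $\tau<0$.
\end{rem}

\section{Quartic integrals}

\begin{prop}\label{quartic}
Let $S_4\ge0$ be a non-zero homogeneous quartic polynomial on $\bR^n$, and let $\mathbb E$ be a non-degenerate centred Gaussian expectation. Then $\log\sum_k(-\tau)^k\,\mathbb E[S_4^k]/k!$ has order $1$.
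\end{prop}
\begin{proof}
We have $S_4(w)\le c|w|^4$ everywhere, and $S_4(w)\ge c'|w|^4$ on an open cone. Radial integration gives $c_1^k(2k)!\le\mathbb E[S_4^k]\le c_2^k(2k)!$. Now use lemma~\ref{trunc}.
\end{proof}

\chapter{Renormalized perturbation theory on the torus}\label{ch2}

\section{Renormalized theories with a complex parameter}

We consider finitely many field components $\phi_i(x)=\sum_p\phi_i(p)e^{ipx}$ on $T$, each commuting or anticommuting. A component is either periodic with dimension $d_i=1$, or a spinor with dimension $d_i=\frac32$. The constant modes of some components may be omitted, in which case their propagator is zero. The free two-point function is
\[
\langle\phi_i(p)\phi_j(q)\rangle=|T|^{-1}\delta_{p+q,0}\,C_{ij}(p,z),
\]
and it pairs only components of equal dimension and statistics. We assume:
\begin{enumerate}
\item[(P1)] At each lattice momentum, $C(p,z)$ is rational in $z$. On the retained modes it is invertible for generic $z$.
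\item[(P2)] There is $\kappa\ge1$ such that, for $|p|\ge\kappa\max(1,|z|)$, $C$ is the restriction of a function which is smooth in $p\in\bR^4$ and holomorphic in $z$. Its derivatives in $(p,z)$ of order $w\le5$ obey $|\nabla^wC_{ij}|\le c|p|^{2d_i-4-w}$.
\end{enumerate}
By (P2), the set $\Pi\subset\bC$ of all poles of the functions $C(p,\cdot)$ is locally finite.

Let $\cV$ be the finite-dimensional complex vector space of \emph{local interactions}. These are integrals over $T$ of constant-coefficient polynomials in the fields, their derivatives and $z$. Each monomial must have an even number of anticommuting factors, an even number of spinors, and dimension at most $4$. Derivatives and $z$ count with dimension $1$, and field-independent terms are included. We impose no symmetry.

Fix a smooth even function $\chi$ on $\bR^4$, equal to $1$ for $|p|\le1$ and to $0$ for $|p|\ge2$. Let $\langle\cdot\rangle_\Lambda$ be the expectation given by Wick's rule with propagator $C^\Lambda=\chi(p/\Lambda)C$. It involves only finitely many modes. The letter $X$ denotes a polynomial in the Fourier modes of the fields.

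\begin{defi}\label{ren}
A \emph{renormalized theory} is a sequence of cut-offs $\Lambda_j\to\infty$ and bare interactions $V_j\in g\,\cV[[g]]$ such that the limits
\[
G_X(g;z):=\lim_{j\to\infty}\langle Xe^{-V_j}\rangle_{\Lambda_j}
\]
exist order by order in $g$, for all $X$ and all $z$ in some open interval $J\subset\bR\setminus\Pi$. We write $Z=G_1$.
\end{defi}

Nothing is assumed about the growth of the counterterms with the order. They may break the symmetries, as is needed to restore Ward identities in the presence of a momentum cut-off~\cite{KK,FHH}. The essential restriction is that they are polynomial in $z$, as in any mass-independent scheme.

\section{Bounds uniform in the order}

\begin{defi}
Let $F=\sum_kF_k(x;z)$ be a formal series in $x$ with coefficients meromorphic in $z\in\bC$. We call $F$ \emph{tame} if there is $\theta\geq0$ such that, for every $R$, some polynomial $P\neq0$ satisfies
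\begin{equation}\label{tame}
|P(z)^{k+1}F_k(x;z)|\le k^{\theta k}|x|^k\qquad(|z|\le R,\ k\ge0).
\end{equation}
\end{defi}

Thus $P^{k+1}F_k$ has no poles in the disc. Factors $c^{k+1}$ can be absorbed into $P$. What matters is that $\theta$ does not depend on $R$.

\begin{lemma}\label{closure}
Products of tame series are tame. If $F$ is tame and $F_0=1$, then $1/F$ and $\log F$ are tame. If $F$ is tame and $x(g)$ is a $z$-independent series of finite order without constant term, then $F(x(g);z)$ is tame.
\end{lemma}
\begin{proof}
We may assume $|P|\le1$ on the disc. The claim for products is immediate after replacing $P$ by a power. The second claim is lemma~\ref{trunc} with $\lambda=|P(z)|^{-2}$. For the third, choose $\theta'$ such that, for every $K\geq1$, the Taylor polynomial of degree $K$ of $x(g)$ has norm at most $1$ for $|g|\le(2K)^{-\theta'}$. By Cauchy's estimate, the coefficient of $g^K$ in $F(x(g);z)$ is at most $(2K)^{\theta'K}(K+1)|P(z)|^{-K-1}K^{\theta K}$.
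\end{proof}

The next proposition uses Polchinski's flow equation~\cite{Pol} and the inductive scheme of Keller, Kopper and Salmhofer~\cite{KKS}. For the flow equation with discrete momenta see also~\cite{KMR}. We treat $z$ like a momentum, and make no attempt to optimize the exponent.

\begin{prop}\label{bounds}
For each $\Lambda_0\ge\kappa$ there is an invertible formal power series map $r\mapsto V^{\Lambda_0}(r)$ of $\cV$ to itself, fixing $0$, with the following properties.
\begin{enumerate}
\item[(i)] Its linear part is the identity plus terms which lower the number of fields.
\item[(ii)] The series $G_X^{\Lambda_0}(r;z):=\langle Xe^{-V^{\Lambda_0}(r)}\rangle_{\Lambda_0}$ is tame with $\theta=32$. For given $X$ and $R$, the polynomial $P$ can be chosen to vanish only on $\Pi$ and to be the same for all large $\Lambda_0$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: the flow.} For $V\in\cV$ and $\kappa\le\Lambda\le\Lambda_0$, define $e^{-L^\Lambda}$ as the Gaussian convolution of $e^{-V}$ with propagator $C^{\Lambda_0}-C^\Lambda$, as a formal series in $V$. We expand it in graded symmetric kernels, suppressing the component indices:
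\[
L^\Lambda=|T|\sum_{n\ge0}\ \sum_{p_1+\dots+p_n=0}L_n(p_1,\dots,p_n;z)\,\phi(p_1)\cdots\phi(p_n).
\]
With $\dot C=\partial_\Lambda C^\Lambda$, the kernels satisfy
\begin{equation}\label{flow}
\begin{split}
\partial_\Lambda L_n={}&\binom{n+2}{2}\frac1{|T|}\sum_q\pm\,\dot C(q)\,L_{n+2}(q,-q,p_1,\dots,p_n)\\
&+\frac12\sum_{n_1+n_2=n+2}n_1n_2\,{\rm Sym}\big[\pm L_{n_1}(p_1,\dots,p_{n_1-1},q)\,\dot C(q)\,L_{n_2}(-q,p_{n_1},\dots,p_n)\big].
\end{split}
\end{equation}
In the second line $q$ is fixed by momentum conservation, and ${\rm Sym}$ is the graded average over permutations of the legs. The signs play no role.

At $\Lambda=\Lambda_0$ the kernels are those of $V$. A kernel whose legs have total dimension $d$ is then a polynomial in $(p,z)$ of degree at most $4-d$. At each order in $V$, the system~\eqref{flow} is finite and triangular. We use it to define the kernels for all \emph{real} momenta with sum zero, keeping the lattice sum in the first line. Since $\dot C$ is supported in $\Lambda\le|q|\le2\Lambda$, (P2) shows that the kernels are smooth in $p$ and holomorphic in $z$ for $|z|\le\Lambda/\kappa$. One-leg kernels of omitted modes do not enter the right-hand side, and we discard them. Every kernel has an even number of spinor legs, so $d$ is an integer.

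Let $r\in\cV$ be the interaction whose kernels are the Taylor polynomials of degree $4-d$, at $(p,z)=0$, of the kernels of $L^\kappa$. To first order, $r$ differs from $V$ only by self-contractions, which lower the number of fields. So the formal map $V\mapsto r$ is invertible. Its inverse is $V^{\Lambda_0}$, and (i) holds.

\emph{Step 2: bounds on the kernels.} Let $|r|\le1$, and let $L_{k,n}$ be the part of $L_n$ of degree $k\geq1$ in $r$. It vanishes for $n>2k+2$. Let $\nabla^w$ be the $w$-th total derivative in $(p,z)$ on the space $\sum p_i=0$, measured with the norm $\max(|p_1|,\dots,|p_n|,|z|)$. Fix $K\ge1$ and put $\delta=1/(2K)$. We claim that
\begin{equation}\label{ind}
|\nabla^wL_{k,n}|\le Y^{\nu}\Lambda^{4-d-w+k\delta},\qquad\nu=3k-\tfrac n2,\qquad Y=c_0K^{10},
\end{equation}
for $k\le K$ and $w\le5$, on the convex set $|p_i|\le2\Lambda$, $|z|\le\Lambda/\kappa$. Here $c_0$ is independent of $K,\Lambda,\Lambda_0$.

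We use induction, upwards in $k$ and, for fixed $k$, downwards in $n$. The right-hand side of~\eqref{flow} then contains only kernels which are already bounded, at arguments in the stated set. Note that $\nu\ge1$, and that in each term on the right-hand side the exponents of $Y$ add up to $\nu-1$. If the contracted components have dimension $d_i$, then $|\nabla^w\dot C|\le c\Lambda^{2d_i-5-w}$.

In the first line of~\eqref{flow} there are at most $c\Lambda^4$ momenta $q$, and the binomial is at most $cK^2$. In the second line there are at most $cK^2$ choices of degree and leg number for the first factor, and $n_1n_2\le cK^2$. The arguments of the three factors depend on $(p,z)$ through linear maps of norm at most $cK$, so the derivatives cost at most $cK^5$. In both lines the powers of $\Lambda$ combine in the same way, and we find
\[
|\nabla^w\partial_\Lambda L_{k,n}|\le cK^9Y^{\nu-1}\Lambda^{3-d-w+k\delta}.
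\]

If $d+w\ge5$, then $\nabla^wL_{k,n}$ vanishes at $\Lambda_0$. We integrate from $\Lambda$ to $\Lambda_0$ at fixed $(p,z)$. This is allowed because the domains grow with $\Lambda$. Since $4-d-w+k\delta\le-\frac12$, we obtain the bound $cK^9Y^{\nu-1}\Lambda^{4-d-w+k\delta}$.

If $d+w\le4$, then at $(p,z)=0$ and $\Lambda=\kappa$ the derivative $\nabla^wL_{k,n}$ is bounded by $c$ for $k=1$, and vanishes for $k>1$. We integrate from $\kappa$ to $\Lambda$ at $(p,z)=0$, which costs a factor at most $1/\delta=2K$. We then extend the bound to the whole domain by
\[
|\nabla^wL_{k,n}(p,z)|\le|\nabla^wL_{k,n}(0,0)|+2\Lambda\sup|\nabla^{w+1}L_{k,n}|,
\]
descending in $w$ in at most five steps.

In all cases we obtain $cK^{10}Y^{\nu-1}\Lambda^{4-d-w+k\delta}$, with $c$ independent of $c_0$. This proves~\eqref{ind} if $c_0\ge\max(c,1)$.

\emph{Step 3: the remaining modes.} Given $X$ and $R$, fix $\Lambda>\kappa\max(1,R)$ larger than all momenta in $X$. For $\Lambda_0\ge\Lambda$ we have $G_X^{\Lambda_0}=\langle Xe^{-L^\Lambda}\rangle_\Lambda$. Only the finitely many modes with $|p|\le2\Lambda$ contribute.

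Constants may now depend on $X$ and $\Lambda$. By~\eqref{ind}, the part of $Xe^{-L^\Lambda}$ of degree $K$ in $r$ is a polynomial in these modes, of degree at most $\deg X+4K$. Its coefficients are holomorphic for $|z|\le R$, and their absolute values have sum at most $c^{K+1}K^{30K}$. Each monomial has at most $c^{K+1}K^{2K}$ Wick pairings, each with at most $(\deg X+2)(K+1)$ propagators. Let $P_0(z)$ be the least common denominator of the propagators of these modes. Then~\eqref{tame} holds with $\theta=32$ and $P$ a small multiple of $P_0^{\deg X+2}$.
\end{proof}

\section{Arbitrary counterterms}

\begin{prop}\label{universal}
In every renormalized theory, the limits in def.~\ref{ren} exist locally uniformly on $\bC\setminus\Pi$. There are tame series $\mathcal G_X(r;z)$ and a $z$-independent formal series $r(g)\in g\,\cV[[g]]$ such that
\[
G_X(g;z)=\mathcal G_X(r(g);z)\qquad\text{for all }X.
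\]
\end{prop}
\begin{proof}
By prop.~\ref{bounds}, Montel's theorem and a diagonal argument, we can pass to a subsequence along which all coefficients of all $G_X^{\Lambda_j}(r;z)$ converge locally uniformly on $\bC\setminus\Pi$. The limits $\mathcal G_X$ are tame.

Write $V_j=V^{\Lambda_j}(r_j(g))$ with $r_j(g)=\sum_{k\geq1}r_{j,k}g^k$. We show by induction on $k$ that $r_{j,k}$ is bounded in $j$. Let $\lambda^j_X(v;z)$ be the term of $G_X^{\Lambda_j}(v;z)$ which is linear in $v$. The coefficient of $g^k$ in $\langle Xe^{-V_j}\rangle_{\Lambda_j}$ equals $\lambda_X^j(r_{j,k};z)$ plus terms which are bounded by the induction hypothesis. So $\lambda_X^j(r_{j,k};z)$ is bounded for $z\in J$.

If $r_{j,k}$ were unbounded, a subsequence of $r_{j,k}/|r_{j,k}|$ would converge to some $v\ne0$. Along it, $\lambda_X^j(v;z)\to0$ for all $X$ and all $z\in J$. Let $n$ be the largest number of fields occurring in $v$, and take for $X$ a Wick-ordered product of $n$ modes. By prop.~\ref{bounds}(i), $\lambda_X^j(v;z)$ is independent of $j$ for large $j$. Up to a non-zero constant, it is the $n$-leg kernel of $v$ contracted with $n$ propagators. By (P1), this polynomial kernel vanishes at all retained lattice momenta and for generic $z\in J$. Hence it is zero, a contradiction.

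Along a further subsequence, $r_j(g)$ therefore converges coefficientwise to some $r(g)$. This gives the stated formula, with locally uniform convergence. The argument can be applied to any subsequence, and the limit is determined by its values on $J$. So the full sequence converges.
\end{proof}

\chapter{From poles to divergence}\label{ch3}

The series $r(g)$ in prop.~\ref{universal} may have infinite order. The following lemma, proved in the appendix, allows us to replace it.

\begin{lemma}\label{artin}
Let $r(g)\in(g\bC[[g]])^n$ be arbitrary. There is $r'(g)\in(g\bC[[g]])^n$ of finite order such that every series $\Phi(g,r)$ of finite order with $\Phi(g,r(g))=0$ also satisfies $\Phi(g,r'(g))=0$.
\end{lemma}

We also use two standard facts of potential theory, see~\cite[ch.~3]{Ran}. First, a countable union of compact polar sets is polar. Second, let $E\subset\bC$ be compact and non-polar, with equilibrium measure $\nu$. Then
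\[
\gamma_E(z)=\int\log|z-w|\,d\nu(w)-\log{\rm cap}\,E
\]
is non-negative, harmonic outside $E$, bounded on bounded sets, and tends to infinity with $|z|$.

\begin{theo}\label{transfer}
In a renormalized theory, let $F$ be $\log Z$ or $G_X/Z$, and let $F^{(j)}$ be the same quantity at cut-off $\Lambda_j$. Suppose that $F^{(j)}=\sum_kF^{(j)}_k(z)\hbar^k$ is a series in $\hbar=g^2$. Suppose further that, for fixed integers $q,q'\ge0$, the functions $z^{qk+q'}F_k^{(j)}(z)$ are holomorphic at $z=0$, and that their values there converge to $f_k$ as $j\to\infty$. Then, with $f=\sum_kf_k\hbar^k$,
\[
\sigma(F(\cdot\,;z))\ge\sigma(f)\qquad\text{for all $z$ outside a polar set.}
\]
\end{theo}
\begin{proof}
Write $F=\sum_kF_k(z)\hbar^k$. The poles of $F_k^{(j)}$ lie in $\Pi$, and $F_k^{(j)}\to F_k$ uniformly on small circles around $0$. So $z^{qk+q'}F_k(z)$ is holomorphic at $0$, with value $f_k$.

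The set of $z\notin\Pi$ where the claim fails is covered by the compact sets
\[
E=\left\{z:\ |z|\le n,\ {\rm dist}(z,\Pi)\ge1/n,\ |F_k(z)|\le n^{k+1}k^{sk}\text{ for all }k\right\},
\]
with $n\geq1$ an integer and $s$ rational, $0\le s<\sigma(f)$. Suppose that one of these sets is not polar.

\emph{Step 1: $F$ is tame.} By prop.~\ref{universal} and lemma~\ref{closure}, $F(g;z)=\cF(r(g);z)$ with $\cF$ tame. For all but finitely many $z\in E$, the series
\[
\Phi_z(g,r)=\cF(r;z)-F(g;z)
\]
has finite order in $(g,r)$, and it vanishes at $r=r(g)$. Lemma~\ref{artin} gives a single series $r'(g)$ of finite order with $F(g;z)=\cF(r'(g);z)$ for all these $z$. The set $E$ is infinite and compact, and the coefficients of both sides are meromorphic in $z$. So the identity holds for all $z$. By lemma~\ref{closure}, $F$ is tame as a series in $g$, hence also as a series in $\hbar$. Let $\theta$ be its exponent.

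\emph{Step 2: the growth at $z=0$.} Let $R>n$, let $P$ be as in~\eqref{tame}, and put $u_k=P^{k+1}F_k$. Then $|u_k|\le k^{\theta k}$ for $|z|\le R$. On $E$ we have $|u_k|\le c^{k+1}k^{sk}$, with $c\ge1$ depending on $R$. Put $m_R=\min_{|z|=R}\gamma_E(z)$, which is positive for large $R$. For $k\geq1$ the function
\[
\log|u_k|-\log(c^{k+1}k^{sk})-\frac{\theta k\log k}{m_R}\,\gamma_E
\]
is subharmonic on $\{|z|<R\}\setminus E$, and its upper limit at every boundary point is at most $0$. By the maximum principle it is non-positive. With $\gamma_0=\sup_{|z|\le1}\gamma_E$, we get
\[
|u_k(z)|\le c^{k+1}k^{(s+\theta\gamma_0/m_R)k}\qquad(|z|\le1).
\]
Choose $\rho\le1$ such that $P$ has no zero in $0<|z|\le\rho$. Then $z^{qk+q'}F_k$ is holomorphic on $|z|\le\rho$, and therefore
\[
|f_k|\le\max_{|z|=\rho}|F_k(z)|\le c^{k+1}k^{(s+\theta\gamma_0/m_R)k}
\]
with a new constant $c$. Thus $\sigma(f)\le s+\theta\gamma_0/m_R$. The numbers $\theta$ and $\gamma_0$ do not depend on $R$, while $m_R\to\infty$. Hence $\sigma(f)\le s$, a contradiction.
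\end{proof}

\chapter{Gauge theories}\label{ch4}

\section{Quantum electrodynamics}

The fields are the photon $A_\mu$ and a Dirac field of mass $m>0$. The parameter $z$ is the photon mass $M$. The free action in Feynman gauge is
\[
\int_T\Big(\tfrac14F_{\mu\nu}F_{\mu\nu}+\tfrac12(\partial_\mu A_\mu)^2+\tfrac12M^2A_\mu A_\mu+\bar\psi(\gamma_\mu\partial_\mu+m)\psi\Big).
\]
The propagators $\delta_{\mu\nu}/(p^2+M^2)$ and $(m-i\gamma\cdot p)/(p^2+m^2)$ satisfy (P1) and (P2). We put $B=gA$. The loop counting parameter is $\hbar=g^2=4\pi\alpha$.

\begin{defi}\label{defQED}
A \emph{renormalized QED} is a renormalized theory with these fields and the following two properties.
\begin{enumerate}
\item[(Q1)] The bare interactions have the form
\[
V_j=\int_Ti\bar\psi\gamma_\mu B_\mu\psi+U_{j,0}(B)+\sum_{k\ge1}\hbar^kU_{j,k}(B,\psi,\bar\psi),\qquad U_{j,k}\in\cV,\quad U_{j,0}(0)=0.
\]
\item[(Q2)] For a constant potential $a$ and $M\in J$, the one-loop amplitudes
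\[
D_j(a;M):=\Big\langle\exp\Big(-\int_Ti\bar\psi\gamma_\mu a_\mu\psi-U_{j,0}(a)\Big)\Big\rangle_{\Lambda_j}
\]
converge to the determinant $D(a)$ of eq.~\eqref{det}, order by order in $a$.
\end{enumerate}
\end{defi}

Condition (Q1) is the usual counting of powers of the charge in the counterterms. Condition (Q2) says that the one-loop determinant is renormalized gauge invariantly. These are the only features of QED that we need. The higher Ward identities may or may not be imposed.

\begin{theo}[Divergence of QED]\label{QED}
Consider any renormalized QED, on any torus $T$ and with any $m>0$. For all $M$ outside a polar set, each of the following series in $\hbar$ has order at least $\frac12$, and in particular radius of convergence zero:
\begin{enumerate}
\item[(a)] the free energy $-\beta^{-1}\log Z$;
\item[(b)] the trace of the photon propagator at zero momentum, i.e.\ $G_X/Z$ with $X=\sum_\mu A_\mu(0)^2$;
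\item[(c)] every electron Green function $G_X/Z$ which does not vanish in the free theory, where $X$ is a monomial of positive degree in the Fourier modes of $\psi$ and $\bar\psi$.
\end{enumerate}
\end{theo}
\begin{proof}
Write $B=a+B'$, where $a$ is the constant mode. Each component of $a$ has variance
\[
\tau=\frac{\hbar}{|T|M^2}.
\]
The propagator of $B'$ is $\hbar$ times a function holomorphic at $M=0$. Let $X$ be $1$ or a monomial as in (c), and let $j$ be large. We average first over $B'$ and the spinors. By (Q1), this gives
\[
\langle Xe^{-V_j}\rangle_{\Lambda_j}=\sum_{l\ge0}\hbar^l\,\cE_\tau[Y_l(\cdot\,;M)],
\]
where each $Y_l$ is a formal series in $a$ with coefficients holomorphic at $M=0$. The first term is $Y_0=D_j(a;M)\,x(a)$, where $x(a)$ is the normalized expectation of $X$ for free spinors in the potential $a$.

Now substitute $\hbar=|T|M^2\tau$. We obtain a series in $\tau$ whose coefficients are holomorphic at $M=0$. At $M=0$ it reduces to $\cE_\tau[D_j(\cdot\,;0)\,x]$. The coefficients of $\log D_j$ are polynomials in $M$ of degree at most four. So (Q2) extends from $M\in J$ to $M=0$, and the series converges coefficientwise to $\cE_\tau[Dx]$.

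Evaluation at $M=0$ commutes with logarithms and quotients. Hence thm.~\ref{transfer} applies to (a) and (c) with $q=2$ and $q'=0$. The series $f$ is
\[
\log\cE_\tau[D]\qquad\text{and}\qquad\cE_\tau[Dx]/\cE_\tau[D]
\]
respectively, with $\tau=\hbar/|T|$.

In case (c), $x(0)\neq0$ by assumption. The function $x$ is a sum of products of entries of $(m-i\gamma\cdot(p+a))/h_p(a)$. Since $|h_p(i\mu)|\ge|\mu|^2-p^2-m^2$, it tends to $0$ at infinity on $i\bR^4$. Let $S$ be the finite set of electron momenta involved in $X$. Then $x\prod_{p\in S}h_p^2$ is a finite-dimensional Grassmann integral, hence a polynomial in $a$. So $Dx$ is entire by lemma~\ref{lemD}(i). By prop.~\ref{dyson}, both series have order at least $\frac12$.

In case (b), $M^2X=a^2/(|T|\tau)$. The same argument applies with $q=q'=2$, and gives
\[
f=\frac{\cE_\tau[a^2D]}{|T|\,\tau\,\cE_\tau[D]}=\frac1{|T|}\big(4+2\tau\partial_\tau\log\cE_\tau[D]\big).
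\]
This has the same order as $\log\cE_\tau[D]$. Finally, there are only countably many monomials $X$, so one polar set serves for all of them.
\end{proof}

\section{Yang-Mills theory}

The gauge group is $SU(N)$ with $N\ge2$, and there is no mass. We expand around a classical solution, the flat connection $a\,dx^0$ with $a={\rm diag}(a_1,\dots,a_N)$ and $\tr a=0$. Its covariant derivative is $\nabla_\mu=\partial_\mu+i\delta_{\mu0}[a,\cdot]$. The gluons $B_\mu$ and the ghosts $\xi,\bar\xi$ are periodic traceless matrix fields of dimension $1$. In background Feynman gauge~\cite{Abb} the action is $S/\hbar$, with
\begin{gather*}
S=\int_T\tr\Big(\tfrac12F_{\mu\nu}F_{\mu\nu}+(\nabla_\mu B_\mu)^2+2\nabla_\mu\bar\xi\,(\nabla_\mu\xi+i[B_\mu,\xi])\Big),\\
F_{\mu\nu}=\nabla_\mu B_\nu-\nabla_\nu B_\mu+i[B_\mu,B_\nu].
\end{gather*}
We write $\Phi=(B,\xi,\bar\xi)=g\phi$, and let $S_{\rm int}$ be the cubic and quartic part of $S$. The propagator of the matrix entry $(i,j)$ is proportional to $[(p_0+a_i-a_j)^2+{\bf p}^2]^{-1}$.

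We omit the constant modes of the diagonal entries. They are the zero modes which move the background, together with their ghosts. Then $-|T|^{-1}\log Z$ is the effective potential for the holonomy $e^{i\beta a}$~\cite{GPY,Wei}, in finite volume and from two loops on.

We introduce $z$ by
\begin{equation}\label{line}
a=a^*+z\,{\rm diag}(\tfrac12,-\tfrac12,0,\dots,0).
\end{equation}
Here $a^*$ is real, $a^*_1=a^*_2$, and $a_i^*-a_j^*\notin(2\pi/\beta)\bZ$ for all other pairs $i<j$. For $N=2$ this means $a^*=0$. Conditions (P1) and (P2) hold, and $S_{\rm int}\in\cV$.

\begin{defi}
A \emph{renormalized Yang-Mills theory} is a renormalized theory with these fields, whose bare interactions have the form
\[
V_j=\hbar^{-1}S_{\rm int}(\Phi)+\sum_{k\ge0}\hbar^kU_{j,k}(\Phi),\qquad U_{j,k}\in\cV,\quad U_{j,0}(0)=0.
\]
\end{defi}

\begin{theo}[Divergence of Yang-Mills theory]\label{YM}
In any renormalized Yang-Mills theory on any torus $T$, the series $\log Z$ has order at least $1$ in $\hbar$, for all $z$ outside a polar set.
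\end{theo}
\begin{proof}
Call the constant modes of the entries $(1,2)$ and $(2,1)$ \emph{soft}, and all other retained modes \emph{hard}. The soft fields $\Phi_s$ have propagator $\hbar/z^2$ times a constant. The hard propagators are holomorphic at $z=0$.

No vertex of $S_{\rm int}$ has exactly one hard leg. Indeed, such a leg would be a constant mode by momentum conservation. It would also lie in the copy of $\mathfrak{sl}_2$ generated by the soft fields, which is stable under $[a,\cdot]$. So it would be soft or omitted.

On soft fields the cubic vertices vanish, being traces of three off-diagonal $2\times2$ matrices. With $W_\mu=(B_\mu)_{12}$, what remains is
\[
S_{\rm int}(\Phi_s)=S_4(W)=|T|\sum_{\mu,\nu}|W_\mu\overline W_\nu-W_\nu\overline W_\mu|^2.
\]

We average $e^{-V_j}$ over the hard modes and collect the connected graphs. The terms of order $\hbar^{-1}$ are trees built from $S_{\rm int}$. A tree with an internal line has a vertex with exactly one hard leg, so only single vertices contribute. The result is
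\[
\exp\Big(-\hbar^{-1}S_4(W)+\sum_{l\ge0}\hbar^l\tilde U_l(\Phi_s;z)\Big),
\]
where the $\tilde U_l$ are formal series in $\Phi_s$ with coefficients holomorphic at $z=0$.

Moreover, $\tilde U_0(0;z)=0$. A vacuum graph of order $\hbar^0$ would be either a one-loop graph built from $S_{\rm int}$, or a tree with one vertex from $U_{j,0}$ and all others from $S_{\rm int}$. The vertices of $S_{\rm int}$ have at least three legs, so the only possibility is the single vertex $U_{j,0}(0)$, which vanishes.

Now substitute $\Phi_s=z\varphi$ and $\hbar=z^4\tau$. The propagator of $\varphi$ is $\tau$ times a constant, and the exponent becomes
\[
-\tau^{-1}S_4(\varphi)+\sum_{l\ge0}z^{4l}\tau^l\,\tilde U_l(z\varphi;z).
\]
The sum over $l$ vanishes at $z=0$. So $\langle e^{-V_j}\rangle_{\Lambda_j}$ is a series in $\tau$ with coefficients holomorphic at $z=0$. At $z=0$ it equals
\[
\sum_k\frac{(-\tau)^k}{k!}\,\mathbb E[S_4^k],
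\]
where $\mathbb E$ is a non-degenerate Gaussian expectation on $\bC^4=\bR^8$ which does not depend on $j$. The polynomial $S_4$ is non-negative and not zero. The claim follows from prop.~\ref{quartic} and thm.~\ref{transfer} with $q=4$ and $q'=0$.
\end{proof}

\begin{rem}
Almost every line in the Cartan subalgebra with the direction in~\eqref{line} contains an admissible $a^*$. If the counterterms are local polynomials in all of $a$, then by Fubini's theorem $\log Z$ has order at least $1$ for almost every $a$. Massive quarks can be added without changing the proof, because all their modes are hard and they enter the vertices in pairs.
\end{rem}

\chapter*{Conclusions and outlook}

We have shown that the loop expansions of QED and of Yang-Mills theory on the four-torus diverge for generic photon mass, respectively generic holonomy. The statements concern individual observables at fixed kinematics, after the ultraviolet cut-off has been removed. No choice of finite renormalizations which is polynomial in the parameter restores convergence. For QED, the exponent $\frac12$ is the one predicted from Dyson's instability in~\cite{IPZ,BF}. It is only a lower bound, and renormalons may make the true order equal to $1$.

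Several questions remain. Thm.~\ref{transfer} gives no information at a prescribed value of $z$. In infinite volume the poles merge into a cut, and the argument of chapter~\ref{ch3} fails. Schemes whose counterterms are not polynomial in $M$, such as the on-shell scheme for a massive photon, are not covered. The potential in thm.~\ref{YM} is defined in a particular gauge, and a version for gauge invariant quantities would be desirable. Finally, our observables are Euclidean. They show that convergence in $\hbar$ cannot be expected in thermal states, but we have not proved a statement about the real-time star product of~\cite{Col} itself.

\appendix
\chapter{Proof of lemma~\ref{artin}}

The results of this appendix are special cases of the theory of Gevrey rings~\cite{Zur}. We include proofs for completeness.

\begin{lemma}\label{ift}
The series of finite order form a ring. It is closed under partial derivatives, under division by a variable when this is possible, and under substitution of series of finite order without constant term. If $\lambda(y)$ is linear and $\Phi(g,y,s)$ has finite order, with $s$ a single variable, then the formal solution $s(g,y)$ of
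\[
s=\lambda(y)+g\,\Phi(g,y,s),\qquad s(0,0)=0,
\]
has finite order.
\end{lemma}
\begin{proof}
Sums, products, derivatives and division are clear from the definition. For the rest we use the following criterion. A series $F$ has finite order if and only if there is $b$ such that, for each $K\ge2$, $F$ agrees up to degree $K$ with a holomorphic function $F^{[K]}$ bounded by $K^b$ on the polydisc of radius $K^{-b}$. For necessity take the Taylor polynomial, and for sufficiency use Cauchy's estimate.

Let $F$ and $H$ satisfy the criterion, with $H(0)=0$. By the Schwarz lemma, $H^{[K]}$ maps the polydisc of radius $K^{-3b}$ into that of radius $K^{-b}$. So $F\circ H$ satisfies the criterion.

For the implicit equation, take $b'$ large and $|g|,|y|\le K^{-b'}$. Then $|\lambda(y)+g\Phi^{[K]}|<\frac12K^{-b}$ for $|s|\le\frac12K^{-b}$. By Rouch\'e's theorem, $s=\lambda(y)+g\Phi^{[K]}$ has exactly one root in this disc. The root is holomorphic in $(g,y)$, and it agrees with the formal solution up to degree $K$.
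\end{proof}

\begin{proof}[Proof of lemma~\ref{artin}]
We use induction on $n$, the case $n=0$ being trivial. Let $I$ be the set of series $\Phi(g,r)$ of finite order with $\Phi(g,r(g))=0$. If $I=\{0\}$, take $r'=0$.

Otherwise take $0\neq\Phi\in I$. By Taylor's formula, not all $r$-derivatives of $\Phi$ lie in $I$. Replacing $\Phi$ by a suitable derivative, we may assume that $\Phi\in I$ and
\[
\nabla_r\Phi(g,r(g))=g^\nu v+O(g^{\nu+1}),\qquad 0\neq v\in\bC^n.
\]
After renumbering, $v_1\ne0$. Write $r(g)=r^0(g)+g^{\nu+1}s(g)$, with $r^0$ a polynomial and $s(0)=0$. Expanding around $r(g)$, we find for new variables $s=(s_1,\dots,s_n)$ that
\[
\Phi(g,r^0(g)+g^{\nu+1}s)=g^{2\nu+1}\big(v\cdot s+g\,\Phi_1(g,s)\big).
\]
By lemma~\ref{ift}, $\Phi_1$ has finite order. So does the solution $s_1=\varsigma(g,y)$ of $v\cdot s+g\Phi_1(g,s)=0$, where $y=(s_2,\dots,s_n)$. Since $s(g)$ solves this equation, uniqueness gives $s_1(g)=\varsigma(g,y(g))$. Thus
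\[
r(g)=\Theta(g,y(g)),\qquad\Theta(g,y):=r^0(g)+g^{\nu+1}(\varsigma(g,y),y).
\]
The series $\Theta$ has finite order and no constant term.

Apply the induction hypothesis to $y(g)$, which has $n-1$ components, to obtain $y'(g)$ of finite order. Put $r'(g)=\Theta(g,y'(g))$, which also has finite order. For any $\Psi\in I$, the series $\Psi(g,\Theta(g,y))$ has finite order and vanishes at $y=y(g)$. Hence it vanishes at $y=y'(g)$, that is, $\Psi(g,r'(g))=0$.
\end{proof}

\end{document}
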